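\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{theorem*}{Theorem}
\newtheorem*{corollary*}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\fA}{\mathfrak A}
\newcommand{\fM}{\mathfrak M}
\newcommand{\fh}{\mathfrak h}
\newcommand{\cH}{\mathcal H}
\newcommand{\cJ}{\mathcal J}
\newcommand{\bbZ}{\mathbb Z}
\newcommand{\bbC}{\mathbb C}
\newcommand{\bbH}{\mathbb H}
\newcommand{\bbE}{\mathbb E}
\newcommand{\sa}{\mathsf a}
\newcommand{\sbb}{\mathsf b}
\newcommand{\bA}{\mathbf A}
\newcommand{\eps}{\varepsilon}
\newcommand{\norm}[1]{\lVert #1\rVert}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}
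\DeclareMathOperator{\ex}{ex}

\title{A $C^*$-Algebraic No-Go Theorem for Chern Phases with Zero Correlation Length in Two Spatial Dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A lattice state has zero correlation length if observables separated by more than a fixed distance are exactly uncorrelated. We prove that a pure state of spins or fermions on $\bbZ^2$ with zero correlation length and bounded on-site dimension never lies in the phase of a Chern insulator or topological superconductor with nonzero Chern number. The state may be arbitrarily interacting. We assume no symmetry, no translation invariance, no parent Hamiltonian and no Markov property, and the phase relation allows ancillas and evolutions with rapidly decaying tails.

It follows that the states which are invertible by a finite-depth circuit, out of which one recent model of Kitaev's loop spectrum is built, miss all of these phases. It also follows that no quantum cellular automaton prepares them, and that no loop of finite-depth circuits in three dimensions pumps them.

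The proof compares two properties of a boundary. Zero correlation length yields a boundary state of maximal entropy, which can absorb only a bounded amount of information. A nonzero Chern number makes the Tomita--Takesaki modular flow of a quadrant deliver an unbounded amount.
\end{abstract}

\section{Introduction}

Much of what is known about quantum phases of matter was first learned from exactly solvable models. A chain of decoupled dimers, the toric code and the string-net models all have the same convenient feature: two measurements made more than a few sites apart are exactly independent. A typical gapped ground state only has decaying correlations, but one often regards the tails as inessential, and hopes to find in each phase a representative without them.

This paper is about phases for which that hope fails. The simplest example is the integer quantum Hall effect, whose lattice version is the \emph{Chern insulator}. Its edge carries modes that move in one direction only, and for this reason the phase is called \emph{chiral}. We prove that in a system with finitely many states per site, the tails of its correlations cannot be removed by any interaction.

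\subsection{Motivation and Historical Background}

Kitaev conjectured that the spaces $Y_d$ of invertible gapped systems in $d$ dimensions form a loop spectrum, so that phases parametrized by a space $X$ are classified by $[X,Y_d]$ \cite{KitaevSRE}. Field theory predicts what this spectrum should be \cite{FH}. Spiegel's thesis \cite{Spiegel}, which is our starting point, asks how these predictions can be derived from lattice models, and constructs the predicted $\check H^3(X;\bbZ)$ invariant for $d=1$. Its nontrivial example is a family of dimer states, each of zero correlation length.

In dimension two the prediction contains something new, namely an infinite cyclic group of chiral phases. It is generated by the $p+ip$ superconductor for fermions and by the $E_8$ state for bosons \cite{Kitaev06}. There are now several lattice models of Kitaev's spectrum, and they differ in how they treat tails. Kubota allows decaying interactions \cite{Kubota}. Czajka, Geiko and Thorngren use states that can be disentangled together with an inverse by a finite-depth circuit \cite{CGT}. Jones, Sopenko and Thorngren also use circuits, but on infinite-dimensional sites \cite{JST}. They construct chiral states with zero correlation length in that setting, and they record the belief that this is impossible on finite-dimensional sites. Whether a strictly local model with finite-dimensional sites can reproduce the predicted classification depends on that belief.

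It has been proved before under additional hypotheses. Dubail and Read treated translation-invariant free fermions \cite{DR}. For commuting Hamiltonians with a conserved charge, the Hall conductance vanishes by work of Kapustin and Fidkowski \cite{KF} and of Zhang, Levin and Bachmann \cite{ZLB}. Kitaev gave a related argument for the energy current of a commuting Hamiltonian \cite{Kitaev06}.

The closest earlier result is due to Li, Lin, McGreevy and Shi \cite{LLMS}. They show that a state on finite-dimensional sites has vanishing modular commutator if it satisfies the entanglement bootstrap axiom A1, which is an exact Markov property. Yang has given a quantitative version \cite{Yang}. Zero correlation length does not imply A1, however. Finite-depth circuits preserve the former and can destroy the latter, and without A1 the modular commutator can be nonzero in a nonchiral phase \cite{GL}. Sopenko has recently used modular flow to define the chiral central charge of a boundary algebra \cite{Sopenko}. That index distinguishes chiral phases from the trivial one, whereas our question is which states a chiral phase can contain.

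\subsection{Outline and Main Results}

Section~\ref{sec:background} gives the definitions and reduces the problem to one explicit model. Our main result is the following.

\begin{theorem*}[\ref{thm:main}]
Let $\psi$ be an even pure state of a spin or fermion system on $\bbZ^2$ with bounded on-site dimension. If $\psi$ has zero correlation length, then no tensor power of $\psi$ is in the same phase as a Chern insulator or topological superconductor with nonzero Chern number.
\end{theorem*}

Fermionic ancillas are allowed in the phase relation. The theorem therefore applies to every spin state that becomes a Chern insulator with nonzero Chern number after trivial fermions are added, which is the usual description of the $E_8$ phase and its nonzero multiples.

\begin{corollary*}[\ref{cor:circuits}]
With bounded on-site dimension, none of these phases contains a state that is invertible by a finite-depth circuit, or a state prepared by a quantum cellular automaton. None of them is pumped by a loop of three-dimensional finite-depth circuits based at a product state.
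\end{corollary*}

In Section~\ref{sec:capacity} we cut a state of zero correlation length along a line and flatten its entanglement spectrum. Counting dimensions shows that operators near a half-line can make only boundedly many orthogonal copies of the resulting state while respecting its local constraints.

In Section~\ref{sec:transport} we assume that the Chern number is nonzero, and make a second cut along a ray perpendicular to the first. The two cuts bound a quadrant. We know nothing about its modular flow near the first cut, but far along the ray the flow is that of free fermions and runs in one direction. Using this alone, we transport operators that make arbitrarily many copies off the ray. In Section~\ref{sec:proof} we localize those operators near the half-line and reach a contradiction.

Several ideas are borrowed. That modular flow in a chiral state pumps entropy into a region too small to hold it is the idea of \cite{LLMS}, where the pumping is controlled by axiom A1. Sections~\ref{sec:capacity} and~\ref{sec:transport} are what allow us to drop that axiom. Lemma~\ref{lem:filters}(b) is the Knill--Laflamme condition \cite{KL}, and Lemma~\ref{lem:cleaning} is a free-fermion version of the cleaning lemma of Bravyi and Terhal \cite{BT}.

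We should also say what is not proved. If the predicted classification is correct, then the theorem covers every nontrivial invertible phase in two dimensions. We do not prove that classification, so we do not show that every invertible state with zero correlation length is trivial. Chiral phases with anyons are not covered either.

\section{Mathematical Background}\label{sec:background}

\subsection{Lattice Systems and Their Phases}

We write sites as $z=(x,y)\in\bbZ^2$ and use the maximum norm. The closed $r$-neighborhood of a set $X$ is $X^{+r}$, and $\bbH=\{y\geq0\}$ is the upper half-plane. The symbol $O(t^{-\infty})$ denotes a quantity bounded by $C_i(1+t)^{-i}$ for every $i$.

Each site carries a $\bbZ_2$-graded Hilbert space $\cH_z$ of dimension at most $q$. Spin systems are the case of trivial grading. For finite $X$, let $\cH_X$ be the graded tensor product of the $\cH_z$ with $z\in X$, and let $\fA_X=\mathcal B(\cH_X)$. For infinite $X$, let $\fA_X$ be the norm closure of the union of the algebras of its finite subsets. The quasi-local algebra is $\fA=\fA_{\bbZ^2}$. All states are even, meaning that they vanish on odd elements.

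\begin{definition}
A state $\psi$ has \emph{zero correlation length} if there is an integer $r\geq1$ such that $\psi(AB)=\psi(A)\psi(B)$ for all $A\in\fA_X$ and $B\in\fA_Y$ with $\dist(X,Y)>r$.
\end{definition}

\begin{definition}
An automorphism $\alpha$ is \emph{locally generated} if it is the time-one evolution of a piecewise continuous family of even self-adjoint interactions $\Phi_t(Z)\in\fA_Z$ satisfying
\[
\sup_t\sum_{Z\ni z,z'}\norm{\Phi_t(Z)}=O(|z-z'|^{-\infty}).
\]
Two pure states are in the \emph{same phase} if, after each is stacked with a pure product state, they differ by a locally generated automorphism.
\end{definition}

We will mostly work with the CAR algebra over $\fh=\ell^2(\bbZ^2)\otimes\bbC^m$. Its creation operators $c^*(g)$ are linear in $g$, and $c^\#$ stands for either $c$ or $c^*$. The letter $e$ denotes a standard basis vector of $\fh$, located at the site $z_e=(x_e,y_e)$. Let $\bbE_X$ be the trace-preserving conditional expectation onto $\fA_X$. On even elements it is the average over conjugations by the Majorana operators outside $X$. Hence, for even $A$,
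\begin{equation}\label{eq:average}
\norm{A-\bbE_X(A)}\leq\sum_{z_e\notin X}\big(\norm{[c(e),A]}+\norm{[c^*(e),A]}\big).
\end{equation}

Let $\alpha$ be locally generated, and let $\beta$ be generated by those interaction terms of $\alpha$ that are supported in $\bbH$. We use two standard consequences of the Lieb--Robinson bounds \cite{NSY1,NSY2}. There is a function $f(t)=O(t^{-\infty})$ such that, for even $A\in\fA_X$ and $X\subset X'$,
\begin{equation}\label{eq:LR1}
\norm{\gamma(A)-\bbE_{X'}\gamma(A)}\leq\norm A\sum_{z\in X,\ z'\notin X'}f(|z-z'|),\qquad \gamma\in\{\alpha,\beta,\beta^{-1}\}.
\end{equation}
If $\gamma=\beta^{\pm1}$ and $X'\subset\bbH$, then $z'$ may be restricted to $\bbH$. Furthermore, if $X\subset\bbH$, then
\begin{equation}\label{eq:LR2}
\norm{\alpha(A)-\beta(A)}\leq\norm A\sum_{z\in X,\ z'\notin\bbH}f(|z-z'|).
\end{equation}

\subsection{A Model Chern Insulator}\label{subsec:model}

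Given a projection $P$ on $\fh$, set
\[
d_+(g)=c^*(Pg)\qquad\text{and}\qquad d_-(g)=c((1-P)g).
\]
The quasi-free state $\chi_P$ is the pure state annihilated by all of these operators. It is a \emph{Chern insulator} if $P$ is translation invariant with smooth Fourier transform. Its Chern number is that of the resulting bundle over the Brillouin torus. A \emph{topological superconductor} is defined in the same way from a Bogoliubov--de Gennes projection. Two copies of a topological superconductor form a Chern insulator with the same Chern number, by pairing the two copies of each Majorana operator into one complex fermion.

The following model is a Thouless pump whose parameter is the vertical momentum $k$. Take two orbitals per site, and regard them as vertical wires $\sa_x$ and $\sbb_x$. For $|k|<\pi/2$ define
\[
\eps(k)=\tan k\qquad\text{and}\qquad\lambda(k)=\frac1{1+e^{\eps(k)}}.
\]
Let $P_1$ project, at momentum $k$, onto the span of the orthonormal vectors
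\begin{align*}
\sqrt{\lambda(k)}\,\sa_x+\sqrt{1-\lambda(k)}\,\sbb_{x+1}&\qquad\text{if }-\pi/2<k<\pi/2,\\
\sqrt{\lambda(k-\pi)}\,\sbb_x+\sqrt{1-\lambda(k-\pi)}\,\sa_x&\qquad\text{if }\pi/2<k<3\pi/2,
\end{align*}
where $x\in\bbZ$. The two formulas agree to infinite order at the endpoints, so $P_1$ has a smooth Fourier transform. The first half of the Brillouin torus covers the Bloch sphere once and the second half maps into a meridian. The Chern number is therefore $\pm1$.

\begin{lemma}\label{lem:reduction}
If Theorem~\ref{thm:main} is false, then there are a pure state $\psi$ with zero correlation length on the CAR algebra over some $\fh$, and a locally generated automorphism $\alpha$, such that
\begin{equation}\label{eq:reduction}
\psi\circ\alpha=\chi_P,\qquad P=P_1^{\oplus\nu}\oplus P_0,
\end{equation}
where $\nu\geq1$ and $P_0$ is diagonal in the standard basis.
\end{lemma}

\begin{proof}
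Tensor powers, reflections and stacking with product states preserve zero correlation length. We may thus assume that $\psi$ is in the phase of a Chern insulator with the same Chern number as $P_1^{\oplus\nu}$ for some $\nu\geq1$. Complex bundles over the torus are classified by rank and Chern number. After adding constant bands, the two projections are therefore joined by a smooth path $P_t$. The operator $i[\dot P_t,P_t]$ has a rapidly decaying kernel, and its second quantization generates an automorphism relating the two states.

After absorbing ancillas into $\psi$, we have $\psi\circ\alpha=\chi_{P_1^{\oplus\nu}}\otimes\phi$ for a pure product state $\phi$. Embed each on-site space of $\phi$ into a fixed finite-dimensional Fock space, by an even isometry that sends the vector of $\phi$ to an occupation basis vector. Transport the states along these isometries and extend each interaction term by zero. This gives \eqref{eq:reduction}.
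\end{proof}

\subsection{Modular Theory for a Vector That Is Not Separating}\label{subsec:modular}

Let $\fM$ be a von Neumann algebra on $\cH$ and let $\Omega$ be a unit vector. Let $s\in\fM$ and $s'\in\fM'$ be the projections onto the closures of $\fM'\Omega$ and $\fM\Omega$. The algebras $s\fM s$ and $s'\fM's'$ act faithfully on $ss'\cH$, where they are commutants of each other and $\Omega$ is cyclic and separating. Let $\Delta$, $\cJ$ and $\sigma_t$ be the modular operator, conjugation and group of $s\fM s$ \cite[Sec.~2.5]{BR}. We define contractions on all of $\cH$ by
\[
U_t=\Delta^{it}ss'.
\]

A \emph{column} over $\fM$ is an operator $\cH\to\cH^N$ with entries in $\fM$. Operators on $\cH$ act on $\cH^N$ componentwise. A tuple $(A_1,\dots,A_N)$ is a \emph{row contraction} if $\sum_jA_jA_j^*\leq1$. By the Schwarz inequality, unital completely positive maps preserve row contractions.

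\begin{lemma}\label{lem:modular}
\begin{enumerate}
\item[(a)] If $A\in\fM$, $A'\in\fM'$ and $\mu>0$, then
\[
\Big\lVert\frac1{1+\mu\Delta}U_0A'\Omega-\frac{\mu\Delta}{1+\mu\Delta}U_0A\Omega\Big\rVert\leq\frac1{2\sqrt\mu}\norm{A'^*\Omega-\mu A^*\Omega}.
\]
\item[(b)] If $B,B_1\in\fM$ and $\bA'$ is a column over $\fM'$, then
\[
\norm{U_tB\bA'\Omega-B_1U_t\bA'\Omega}\leq\norm{\bA'}\,\norm{U_tB\Omega-B_1\Omega}.
\]
The same holds with $\fM$ and $\fM'$ exchanged.
\item[(c)] Let $(L_j)$ be a row contraction in $\fM$, let $t,E\in\mathbb R$, and let $\kappa(v)=\pi^{-1/2}e^{-(v-t)^2}$. Then
\[
A_j=\int\kappa(v)e^{-ivE}\sigma_{-v}(sL_js)\,dv
\]
is a row contraction, and there are $A_j'\in\fM'$ with $A_j'\Omega=A_j\Omega$ and $\sum_jA_j'^*A_j'\leq e^{E+1/2}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) We have $U_0A'\Omega=\Delta^{1/2}\cJ U_0A'^*\Omega$ and $\Delta^{1/2}U_0A\Omega=\cJ U_0A^*\Omega$. The vector on the left is therefore $\Delta^{1/2}(1+\mu\Delta)^{-1}\cJ U_0(A'^*\Omega-\mu A^*\Omega)$, and $\sqrt u/(1+\mu u)\leq1/(2\sqrt\mu)$ for $u\geq0$.

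(b) Let $\bA'_t$ be the column over $s'\fM's'$ that acts as $\Delta^{it}s'\bA's'\Delta^{-it}$ on $ss'\cH$. Then $\norm{\bA'_t}\leq\norm{\bA'}$, and $U_t\bA'\xi=\bA'_tU_t\xi$ for $\xi\in s'\cH$. Taking $\xi=B\Omega$ and $\xi=\Omega$ shows that the vector on the left is $\bA'_t(U_tB\Omega-B_1\Omega)$.

(c) The row $(A_j)$ is an average of row contractions. Its entries are analytic, and
\[
\sigma_{i/2}(A_j)=e^{E/2}\int\kappa(v+i/2)e^{-ivE}\sigma_{-v}(sL_js)\,dv.
\]
Since $|\kappa(v+i/2)|=e^{1/4}\kappa(v)$, this row has norm at most $e^{E/2+1/4}$. Take $A'_j\in s'\fM's'$ to be the element that acts as $\cJ\sigma_{i/2}(A_j)^*\cJ$.
\end{proof}

\section{The Capacity of a Flat Boundary}\label{sec:capacity}

Throughout this section, $\psi$ is a pure state with zero correlation length and range $r$, and $\Omega_\psi$ is its GNS vector. Nothing here depends on the phase of $\psi$.

\subsection{Flattening the Entanglement Spectrum}

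For finite $X$, let $\rho_X\in\fA_X$ be the density matrix of $\psi$. Let $\Pi_X$ be its support projection and let $n_X$ be its rank. Define
\[
F_X=n_X^{-1/2}\rho_X^{-1/2},
\]
where the inverse is taken on the support. These operators are even, and the vector $F_X\Omega_\psi$ has density matrix $\Pi_X/n_X$ on $\fA_X$.

Because $\psi$ is pure and even, its GNS space is a graded tensor product $\cH_X\otimes\cH'$, with $\fA_{X^c}$ weakly dense in the graded factor $\mathcal B(\cH')$. In particular, the range of $\Pi_X$ is the closure of $\fA_{X^c}\Omega_\psi$. By the Schmidt decomposition, $F_X\Omega_\psi=F'\Omega_\psi$, where $F'$ is built in the same way from the density matrix $\rho'$ on $\cH'$.

\begin{lemma}\label{lem:filters}
All sets below are finite.
\begin{enumerate}
\item[(a)] If $X\subset Y$, then $\Pi_Y\leq\Pi_X$ and $n_X\leq n_Y\dim\cH_{Y\setminus X}$. If $\dist(X,Y)>r$, then $n_{X\cup Y}=n_Xn_Y$.
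\item[(b)] The operator $F_S$ is isometric on the range of $\Pi_{S^{+r}}$.
\item[(c)] If $S^{+r}\subset D$, then $F_D\Omega_\psi$ induces the state $\psi$ on $\fA_S$, and $F_SF_D\Omega_\psi=F_{D\setminus S}\Omega_\psi$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (a) holds because $\rho_X$ is a partial trace of $\rho_Y$ in the first case, and $\rho_{X\cup Y}=\rho_X\rho_Y$ in the second. For (b), if $A$ and $B$ are supported outside $S^{+r}$, then
\[
\langle F_SA\Omega_\psi,F_SB\Omega_\psi\rangle=\psi(F_S^2)\psi(A^*B)=\psi(A^*B).
\]
For (c), write the GNS space as $\cH_{D\setminus S}\otimes\cH_S\otimes\cH'$. Since $S$ and $D^c$ are uncorrelated, the density matrix on the last two factors is $\rho_S\otimes\rho'$. The first claim follows from $F_D\Omega_\psi=F'\Omega_\psi$. Moreover, $F_SF'$ is the normalized inverse square root of $\rho_S\otimes\rho'$, so the Schmidt decomposition gives $F_SF'\Omega_\psi=F_{D\setminus S}\Omega_\psi$.
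\end{proof}

\subsection{Counting Dimensions}

In the next lemma, one should picture $I$ as a piece of $D$ along its boundary, cut off from the remainder $J$ by a slit $S$. The two are connected only through $G$, which covers the ends of the slit.

\begin{lemma}\label{lem:count}
Let $D=I\sqcup J\sqcup G\sqcup S$ be finite, with $\dist(I,J)>r$ and $S^{+r}\subset D$. Let $Z=I\cup S^{+r}$. If $(A_j)$ is a row contraction supported in $(I\cup G)\setminus S^{+r}$, then
\[
\sum_j\norm{\Pi_ZA_jF_D\Omega_\psi}^2\leq(\dim\cH_G)^2.
\]
\end{lemma}

\begin{proof}
Put $Y=D\setminus S$ and $\xi=A_jF_D\Omega_\psi$. Both $A_j$ and the operator $F'$ associated with $D$ act outside $S^{+r}$. Thus $\xi$ lies in the range of $\Pi_{S^{+r}}$, and so does $\Pi_Z\xi$. The projection $\Pi_I$ dominates $\Pi_Z$ and commutes with $F_S$. By Lemma~\ref{lem:filters}(b),
\[
\norm{\Pi_Z\xi}^2=\langle F_S\Pi_Z\xi,F_S\xi\rangle=\langle F_S\Pi_Z\xi,\Pi_IF_S\xi\rangle\leq\norm{\Pi_Z\xi}\,\norm{\Pi_IF_S\xi}.
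\]
Lemma~\ref{lem:filters}(c) gives $F_S\xi=A_jF_Y\Omega_\psi$. Now use $\Pi_Y\leq\Pi_J$ and the fact that $A_j$ commutes with $\Pi_J$. With traces taken over $\cH_Y$,
\[
\sum_j\norm{\Pi_IA_jF_Y\Omega_\psi}^2=\frac1{n_Y}\sum_j\tr(\Pi_IA_j\Pi_YA_j^*)\leq\frac{\tr(\Pi_I\Pi_J)}{n_Y}=\frac{n_In_J\dim\cH_G}{n_Y}.
\]
Finally, $n_In_J=n_{I\cup J}\leq n_Y\dim\cH_G$ by Lemma~\ref{lem:filters}(a).
\end{proof}

We now pass to the half-plane. Define a wedge along the negative $x$-axis, a box at its tip, and a thickened wedge with the tip removed:
\[
W=\{z\in\bbH:2x\leq-y\},\qquad B_R=\{z\in\bbH:|z|\leq R\},\qquad W_R=(W^{+3r}\cap\bbH)\setminus B_R.
\]

\begin{theorem}\label{thm:capacity}
There is a state $\tau$ on $\fA$ that agrees with $\psi$ on $\fA_{\{y\geq r\}}$ and has the following property. For every $R$ there is a constant $C_R$ such that, for every row contraction $(A_1,\dots,A_N)$ supported in a finite subset of $W\cup B_R$, there is an even projection $\Pi\in\fA_{W_R}$ with
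\[
\tau(\Pi)=1\qquad\text{and}\qquad\sum_j\tau(A_j^*\Pi A_j)\leq C_R.
\]
\end{theorem}

The point is that $C_R$ depends neither on $N$ nor on the size of the support.

\begin{proof}
Let $D_L=[-L,L]\times[0,L]$, and let $\tau$ be a weak* limit point of the states induced by $F_{D_L}\Omega_\psi$ as $L\to\infty$. By Lemma~\ref{lem:filters}, it agrees with $\psi$ on $\fA_{\{y\geq r\}}$, and $\tau(\Pi_Z)=1$ for every finite $Z\subset\bbH$.

Choose $p$ so that the $A_j$ are supported in $T\cup B_R$, where $T=W\cap\{x\geq-p\}$. Write $\delta(z)=\dist(z,T)$, and define subsets of $\bbH$ by
\[
G=B_{R+r}\cup\{r<\delta\leq2r,\ y<r\},\qquad I=\{\delta\leq r\}\setminus G,\qquad S=\{r<\delta\leq2r\}\setminus G.
\]
For large $L$, let $J$ be the rest of $D_L$. Then $\dist(I,J)>r$. The set $S^{+r}$ lies in $D_L$ and is disjoint from $T\cup B_R$, which is contained in $I\cup G$. Hence Lemma~\ref{lem:count} applies, with $Z=I\cup S^{+r}\subset W_R$ independent of $L$.

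A point with $0\leq y<r$ and $r<\delta\leq2r$ has $0<x\leq2r$ or $-p-2r\leq x<-p$. Therefore $|G|\leq|B_{R+r}|+4r^2$. Take $\Pi=\Pi_Z$ and $C_R=q^{2|B_{R+r}|+8r^2}$, and let $L\to\infty$.
\end{proof}

\section{Modular Transport in a Chern Phase}\label{sec:transport}

In this section we assume \eqref{eq:reduction}, and $\tau$ is any state that agrees with $\psi$ on $\fA_{\{y\geq r\}}$. Zero correlation length will not be used. Let $(\cH,\Omega)$ be the GNS representation of
\[
\omega=\tau\circ\beta,
\]
and regard $\fA$ as acting on $\cH$. Let $\Theta$ be the unitary that implements the grading and fixes $\Omega$. We apply Section~\ref{subsec:modular} to
\[
\fM=\fA_Q'',\qquad Q=\{x\leq0,\ y\geq0\}.
\]
The operator $\Theta$ commutes with $s$, $s'$ and $\Delta$. If $g$ is supported outside $Q$, then $c^\#(g)\Theta\in\fM'$.

\begin{lemma}\label{lem:vacuum}
There is a function $w:\bbZ\to[0,1]$, with $w(y)=1$ for $y\leq0$ and $w(y)=O(y^{-\infty})$ for $y\geq0$, such that
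\[
\norm{d_\pm(g)\Omega}\leq\norm g_w:=\sum_e|\langle e,g\rangle|\,w(y_e).
\]
\end{lemma}

\begin{proof}
It suffices to treat a basis vector $e$ of large height $y$. The even operator $A=d_\pm(e)^*d_\pm(e)$ is within $O(y^{-\infty})$ of an operator supported within distance $y/4$ of $z_e$. By \eqref{eq:LR1} and \eqref{eq:LR2}, both $\beta(A)$ and $\alpha(A)$ are within $O(y^{-\infty})$ of a common element of the algebra on which $\tau$ and $\psi$ agree. Hence $\omega(A)=\chi_P(A)+O(y^{-\infty})=O(y^{-\infty})$.
\end{proof}

\subsection{The Modular Flow Along the Ray}

In each copy of $P_1$, the only coupling between $\{x\leq0\}$ and $\{x\geq1\}$ is between the wires $\sa=\sa_0$ and $\sbb=\sbb_1$, at momenta $|k|<\pi/2$. For a function $\varphi$ of $k$, let $\varphi\sa\in\fh$ be the vector on the wire $\sa$ whose component at height $y'$ is $\frac1{2\pi}\int e^{iky'}\varphi(k)\,dk$. Define $\varphi\sbb$ in the same way.

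Suppose $\varphi$ is smooth with compact support in $|k|<\pi/2$. Then $\varphi\sa+e^{\eps/2}\varphi\sbb$ is in the range of $P$ and $\varphi\sa-e^{-\eps/2}\varphi\sbb$ is in its kernel. By Lemma~\ref{lem:vacuum},
\begin{equation}\label{eq:partners}
\norm{c^*(\varphi\sa)\Omega+c^*(e^{\eps/2}\varphi\sbb)\Omega}\leq\eta(\varphi),\qquad
\norm{c(\varphi\sa)\Omega-c(e^{-\eps/2}\varphi\sbb)\Omega}\leq\eta(\varphi),
\end{equation}
where $\eta(\varphi)=\sum_{l=-1}^1\norm{e^{l\eps/2}\varphi\sa}_w$. Also, $c^\#(\varphi\sa)$ is within $\eta(\varphi)$ of $c^\#(1_\bbH\varphi\sa)\in\fM$.

\begin{definition}
A \emph{packet at height $y\geq2$} is a function $\varphi(k)=e^{-iky}\theta(k)$, where $\theta$ is smooth, is supported in $\{|\eps|\leq4\log y+1\}$, and satisfies
\[
|\theta^{(i)}|\leq C_i\,y^{C+2i/3}\qquad\text{for all }i\geq0.
\]
Estimates for packets may depend on the constants $C$ and $C_i$, but not otherwise on the packet. We write $\varphi_t=e^{-it\eps}\varphi$.
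\end{definition}

Since $|\eps^{(i)}|\leq C_i(1+|\eps|)^{i+1}$, a packet remains a packet after multiplication by $e^{\pm\eps/2}$, by $\lambda$, or by $e^{-it\eps}$ with $|t|\leq\sqrt y$. The next lemma is the only place where we use that all modes move in the same direction.

\begin{lemma}\label{lem:outgoing}
Let $\varphi$ be a packet at height $y$, let $t\geq0$, and put $n=y+t$. At every height $y'\leq3n/4$, the component of $\varphi_t\sa$ is $O((n-y')^{-\infty})$. Consequently $\eta(e^{-ijk}\varphi_t)=O(n^{-\infty})$ for integers $|j|\leq n/4$. For all $j$, this quantity is bounded by a fixed power of $n$.
\end{lemma}

\begin{proof}
The component is an oscillatory integral with amplitude $\theta$ and phase $-S$, where $S(k)=k(y-y')+t\eps(k)$. We have
\[
S'=n-y'+t\eps^2\geq n-y'\geq n/4.
\]
On the support of $\theta$, the higher derivatives satisfy $|S^{(i)}|\leq C_i(\log y)^{i+1}S'$. Each integration by parts thus gains a factor of order $y^{2/3}/(n-y')$, which is $O((n-y')^{-1/3})$. This proves the first claim. The others follow from the decay of $w$, since the $\ell^1$ norms of the vectors involved are bounded by a power of $n$.
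\end{proof}

\begin{proposition}\label{prop:flow}
Let $\varphi$ be a packet at height $y$. Uniformly in $t\geq-\sqrt y$,
\[
U_tc^\#(\varphi\sa)\Omega=c^\#(\varphi_t\sa)\Omega+O(y^{-\infty}),
\]
and the same holds with $\sbb$ in place of $\sa$.
\end{proposition}

\begin{proof}
Write $\xi(\varphi)=c^*(\varphi\sa)\Omega$. By \eqref{eq:partners}, this vector is within $\eta(\varphi)$ of both $\fM\Omega$ and $\fM'\Omega$. Hence
\begin{equation}\label{eq:support}
\norm{(1-U_0)\xi(\varphi)}\leq2\eta(\varphi).
\end{equation}
Apply Lemma~\ref{lem:modular}(a) with $\mu=1$, $A=c^*(1_\bbH e^\eps\varphi\sa)$ and $A'=-c^*(e^{\eps/2}\varphi\sbb)\Theta$. Here $A'^*\Omega=c(e^{\eps/2}\varphi\sbb)\Omega$, so \eqref{eq:partners} gives
\begin{equation}\label{eq:resolvent}
\Big\lVert\frac1{1+\Delta}U_0\xi(\varphi)-\frac\Delta{1+\Delta}U_0\xi(e^\eps\varphi)\Big\rVert\leq\eta(\varphi)+2\eta(e^\eps\varphi).
\end{equation}
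Both estimates hold for every smooth $\varphi$ with compact support in $|k|<\pi/2$.

Informally, \eqref{eq:resolvent} says that $\log\Delta$ acts as $-\eps$. To exponentiate it, consider functions $h(p,k)=\sum_jh_j(p)e^{-ijk}$ with continuous coefficients and $\sum_j\sup|h_j|<\infty$, and define
\[
h\cdot\varphi=\sum_jh_j(\log\Delta)\,U_0\xi(e^{-ijk}\varphi).
\]
If $h(p,k)=f_1(p)f_2(k)$, then $h\cdot\varphi=f_1(\log\Delta)U_0\xi(f_2\varphi)$. Multiplying Fourier series gives
\begin{equation}\label{eq:product}
(h\tilde h)\cdot\varphi=\sum_jh_j(\log\Delta)\big[\tilde h\cdot(e^{-ijk}\varphi)\big].
\end{equation}
Let $\vartheta$ be a fixed smooth function of $|\eps|-4\log y$ that equals $1$ where this quantity is at most $1$, and vanishes where it is at least $2$. For $u\in[0,1]$, set
\[
\tilde h=\vartheta\,\frac{1-e^{p+\eps}}{1+e^p}\qquad\text{and}\qquad h=\vartheta\,(1+e^p)\,\frac{e^{iup}-e^{-iu\eps}}{1-e^{p+\eps}}.
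\]
If $\varphi$ is supported where $\vartheta=1$, then $\tilde h\cdot\varphi$ is the vector in \eqref{eq:resolvent}, and
\[
(h\tilde h)\cdot\varphi=U_u\xi(\varphi)-U_0\xi(\varphi_u).
\]
In the variable $v=p+\eps$ we have
\[
h=\vartheta\,e^{-iu\eps}(1+e^{-\eps}e^v)\frac{e^{iuv}-1}{1-e^v}.
\]
The last fraction and its product with $e^v$ are smooth functions of $v$ with bounded derivatives of every order. Thus every $k$-derivative of $h$ is $O(y^5)$, uniformly in $p$ and $u$, and $\sup|h_j|=y^5\,O(|j|^{-\infty})$.

Now let $\varphi$ be a packet and let $t\geq0$. Apply \eqref{eq:product} to $\varphi_t$, splitting the sum at $|j|=(y+t)/4$. By \eqref{eq:support}, \eqref{eq:resolvent} and Lemma~\ref{lem:outgoing},
\[
U_u\xi(\varphi_t)=\xi(\varphi_{t+u})+O((y+t)^{-\infty}).
\]
The sum of these errors over $t=0,1,2,\dots$ is $O(y^{-\infty})$, which proves the claim for $c^*(\varphi\sa)$ and $t\geq0$. For $-\sqrt y\leq t<0$, apply the result to the packet $\varphi_t$ at time $-t$, multiply by $U_t$, and use \eqref{eq:support}.

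For $c(\varphi\sa)$, take $A=c(1_\bbH e^{-\eps}\varphi\sa)$ and $A'=c(e^{-\eps/2}\varphi\sbb)\Theta$. The same argument then applies to the linear map $\bar\varphi\mapsto c(\varphi\sa)\Omega$, with $\eps$ replaced by $-\eps$. The statements for $\sbb$ follow from those for $\sa$ by \eqref{eq:partners}.
\end{proof}

\subsection{Operators That Make Many Copies}

The modes on the ray are in a thermal state for the modular flow. A thermal state has room to spare: raising its energy by $E$ multiplies the number of available states by about $e^E$. The following lemma makes this precise.

\begin{lemma}\label{lem:ladder}
Let $l\geq1$, $N=2^{2l-1}$ and $e^E=2N$. There is a row contraction $(L_1,\dots,L_N)$ of even local operators on the part of the wire $\sa$ in $Q$ such that $\Psi_0=N^{-1/2}(L_j\Omega)_j$ satisfies
\[
\norm{e^{-(\log\Delta+E)^2/4}\,U_0\Psi_0}\geq\tfrac12.
\]
\end{lemma}

\begin{proof}
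Let $\delta=1/32$. Give a subset $S\subset\{1,\dots,n\}$ the probability $p_S=(1/3)^{|S|}(2/3)^{n-|S|}$, and call $S$ \emph{typical} if $\big||S|-n/3\big|\leq n^{2/3}$. As $n\to\infty$, the ratio $\binom n{|S|+2l}/\binom n{|S|}$ tends to $2N$ uniformly over typical sets. Fix $n$ so large that the typical sets have total probability at least $1-\delta$ and there is an injection
\[
(j,S)\mapsto S_j,\qquad 1\leq j\leq N,\quad S\text{ typical},\qquad\text{with }|S_j|=|S|+2l.
\]
Note that $p_{S_j}=e^{-E}p_S$.

Let $k_0=\arctan(\log2)$, so that $\lambda(k_0)=1/3$. Choose unit vectors $\varphi^1\sa,\dots,\varphi^n\sa$ with disjoint finite supports high on the ray and with momentum concentrated near $k_0$. By Lemma~\ref{lem:vacuum}, we can make the $2n$ operators
\[
c^*\big(\sqrt{1/3}\,\varphi^i\sa+\sqrt{2/3}\,\varphi^i\sbb\big),\qquad c\big(\sqrt{2/3}\,\varphi^i\sa-\sqrt{1/3}\,\varphi^i\sbb\big)
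\]
as small as we like on $\Omega$. The projections onto their kernels commute. We may therefore assume that the projection $\Omega_1$ of $\Omega$ onto the joint kernel satisfies $\norm{\Omega-\Omega_1}\leq\delta$.

Factor $\cH$ into the Fock space of the modes $\varphi^i\sa$, that of the modes $\varphi^i\sbb$, and a remainder. Then
\[
\Omega_1=\Big(\sum_S\sqrt{p_S}\,|S\rangle\otimes|S\rangle'\Big)\otimes\Omega_2.
\]
Here $|S\rangle$ is an occupation basis vector, and $|S\rangle'$ is, up to sign, the occupation basis vector of the complement of $S$. Summing over typical sets, define
\[
L_j=\sum_S|S_j\rangle\langle S|\qquad\text{and}\qquad L_j'=e^{E/2}\sum_S|S\rangle'\langle S_j|'.
\]
These operators are even, so $L_j\in\fA_Q$ and $L_j'\in\fM'$. Direct computation gives
\[
\sum_jL_jL_j^*\leq1,\qquad\sum_jL_j'^*L_j'\leq2N,\qquad L_j'\Omega_1=L_j\Omega_1,\qquad L_j'^*\Omega_1=e^EL_j^*\Omega_1.
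\]

The columns $N^{-1/2}(L_j-L_j')_j$ and $N^{-1/2}(L_j'^*-e^EL_j^*)_j$ annihilate $\Omega_1$, and their norms are at most $3$ and $3e^{E/2}$. The first shows that $\norm{(1-U_0)\Psi_0}\leq3\delta$. Together with Lemma~\ref{lem:modular}(a) for $\mu=e^E$, they give
\[
\Big\lVert\frac{1-e^E\Delta}{1+e^E\Delta}U_0\Psi_0\Big\rVert\leq5\delta.
\]
Finally, $\norm{\Psi_0}\geq1-3\delta$ and $1-e^{-p^2/4}\leq2|\tanh(p/2)|$. The norm in the statement is thus at least $1-16\delta=1/2$.
\end{proof}

\subsection{Transporting the Operators Off the Ray}

We now run the modular flow backwards. Once the operators $L_j$ reach the corner of $Q$ we have no way of following them. Instead we run the flow forwards on a test operator, which then stays in the region where Proposition~\ref{prop:flow} applies.

\begin{theorem}\label{thm:transport}
There is a constant $C$ with the following property. For every $N=2^{2l-1}$ there is a row contraction $(A_1,\dots,A_N)$ of even elements of $\fM$ such that $\Psi=N^{-1/2}(A_j\Omega)_j$ satisfies:
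\begin{enumerate}
\item[(a)] $\norm\Psi\geq1/2$;
\item[(b)] $\Psi=\bA'\Omega$ for a column $\bA'$ over $\fM'$ with $\norm{\bA'}\leq2$;
\item[(c)] $\norm{d_\pm(e)\Psi}\leq Cy_e^{-2}$ for every basis vector $e$ with $y_e\geq2$.
\end{enumerate}
\end{theorem}

\begin{proof}
Take $L_j$, $E$ and $\Psi_0$ from Lemma~\ref{lem:ladder}, and let $y_0$ bound the heights in the supports of the $L_j$. Define $A_j$ by Lemma~\ref{lem:modular}(c) with $t=4y_0$. Then
\begin{equation}\label{eq:Psi}
\Psi=\int\kappa(v)e^{-ivE}U_{-v}\Psi_0\,dv=e^{-itE}e^{-(\log\Delta+E)^2/4}\,U_{-t}\Psi_0.
\end{equation}
This proves (a), and (b) holds because $e^{E+1/2}/N<4$. We also have $\Psi=\bA\Omega$, where $\bA=N^{-1/2}(A_j)_j$ is a column over $\fM$ of norm at most $1$. All constants below are independent of $N$.

We begin the proof of (c) with the operators that live on one side of the ray. Suppose that $d$ is within $\delta$ of $\fM$, or that $d\Theta$ is within $\delta$ of $\fM'$. Commuting the approximating element past $\bA'$ in the first case, and past $\bA$ in the second, gives
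\begin{equation}\label{eq:onesided}
\norm{d\Psi}\leq2\norm{d\Omega}+3\delta.
\end{equation}
Let $y=y_e$. If $e$ does not lie on a wire $\sa$ or $\sbb$, then $Pe$ is supported on the same side of the line $x=1/2$ as $e$, and its part outside $\bbH$ is $O(y^{-\infty})$. In this case (c) follows from \eqref{eq:onesided} and Lemma~\ref{lem:vacuum}.

Suppose that $e$ lies on one of these wires, in any of the $\nu$ copies. Multiply it by a smooth momentum cutoff that equals $1$ on $\{|\eps|\leq4\log y\}$, so as to write $e=g+g'$ with $g$ given by a packet at height $y$. The part of $Pg'$ on the opposite wire has norm at most $y^{-2}$, since $\sqrt{\lambda(1-\lambda)}\leq e^{-|\eps|/2}$. By \eqref{eq:onesided} and Lemmas~\ref{lem:vacuum} and~\ref{lem:outgoing}, $\norm{d_\pm(g')\Psi}=O(y^{-2})$.

It remains to estimate $\zeta=d\Psi$, where
\[
d=d_\pm(g)=c^\#(\varphi\sa)+c^\#(\tilde\varphi\sbb)
\]
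for packets $\varphi$ and $\tilde\varphi$ at height $y$. For $v\geq-\sqrt y$, define
\[
d_v=c^\#(\varphi_v\sa)+c^\#(\tilde\varphi_v\sbb),\qquad B_v=c^\#(1_\bbH\varphi_v\sa)\in\fM,\qquad B_v'=c^\#(\tilde\varphi_v\sbb)\Theta\in\fM'.
\]
All three have norm at most $1$, and $d_v=d_\pm(e^{-iv\eps}g)$. Write $\approx$ for equality up to $O(y^{-\infty})$, uniformly in $v$. By Lemmas~\ref{lem:vacuum} and~\ref{lem:outgoing}, $d_v\approx B_v+B_v'\Theta$ and $d_v\Omega\approx0$. In particular $B_0\Omega\approx-B_0'\Omega$. Since $\Psi$ is even, it follows that
\[
\zeta\approx(B_0\bA-\bA B_0)\Omega\qquad\text{and}\qquad\zeta\approx(B_0'\bA'-\bA'B_0')\Omega.
\]
Thus $\zeta$ is obtained from $\Omega$, up to $O(y^{-\infty})$, by a bounded column over either algebra. Lemma~\ref{lem:modular}(b) and Proposition~\ref{prop:flow} now give $U_vB_0^*\zeta\approx B_v^*U_v\zeta$ and $U_vB_0'^*\zeta\approx B_v'^*U_v\zeta$. Hence $U_vd^*\zeta\approx d_v^*U_v\zeta$, and so
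\begin{equation}\label{eq:test}
\langle\zeta,dU_{-v}\Psi_0\rangle\approx\langle U_v\zeta,d_v\Psi_0\rangle.
\end{equation}

Suppose $v\geq t-\sqrt y$. If $v\geq0$, then $y+v\geq4y_0$. If $v<0$, then $y>4y_0$ and $\varphi_v$ is itself a packet at height $y$. In both cases, Lemma~\ref{lem:outgoing} shows that the part of $\varphi_v\sa$ at heights up to $y_0$ is $O(y^{-\infty})$. Since the $L_j$ are even contractions supported there, $[d_v,L_j]\approx0$. Therefore $d_v\Psi_0\approx0$.

The remaining values of $v$ have $\kappa$-measure at most $e^{-y}$. By \eqref{eq:Psi} and \eqref{eq:test},
\[
\norm\zeta^2=\int\kappa(v)e^{-ivE}\langle\zeta,dU_{-v}\Psi_0\rangle\,dv=O(y^{-\infty}).\qedhere
\]
\end{proof}

\section{The No-Go Theorem}\label{sec:proof}

We keep the notation of Section~\ref{sec:transport}. The operators $A_j$ create almost no excitations far from the $x$-axis, but they may still be supported there. Before we can apply Theorem~\ref{thm:capacity}, we must move their support into a wedge.

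\subsection{Cleaning a Cone}

For $\ell\geq2$, let $\Gamma=\{|x|\leq y,\ y\geq\ell\}$. We measure the excitations of a vector $\zeta$ in this cone by
\[
\ex(\zeta)^2=\sum_{z_e\in\Gamma}\big(\norm{d_+(e)\zeta}^2+\norm{d_-(e)\zeta}^2\big).
\]
Let $V_R=\{z\in\bbH:4x\leq-3y\}\cup B_R$.

\begin{lemma}\label{lem:cleaning}
For each $\ell$ there is a unital completely positive map $\Lambda:\fA\to\fA$ that preserves even elements and has the following properties.
\begin{enumerate}
\item[(a)] For every $\delta>0$ and all sufficiently large $R$, every even $A\in\fA_Q$ satisfies
\[
\norm{\Lambda(A)-\bbE_{V_R}\Lambda(A)}\leq\delta\norm A.
\]
\item[(b)] If $\bA$ is a column of even elements of $\fA$ with $\norm\bA\leq1$ and $\Psi\in\cH^N$, then
\[
\norm{\Lambda(\bA)\Omega-\Psi}\leq\norm{\bA\Omega-\Psi}+2\ex(\Omega)+2\ex(\Psi).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
The idea is to exchange the contents of the cone with a fresh copy of $\chi_P$. Let
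\[
K=P1_\Gamma P+(1-P)1_\Gamma(1-P).
\]
Then $0\leq K\leq1$ and $K$ commutes with $P$. On the CAR algebra over $\fh\oplus\fh$, with fields $c_1$ and $c_2$, let $\gamma$ be the Bogoliubov automorphism of the unitary
\[
\begin{pmatrix}\cos(\pi K/2)&\sin(\pi K/2)\\-\sin(\pi K/2)&\cos(\pi K/2)\end{pmatrix}.
\]
Define $\Lambda(A)$ by placing $A$ in the first copy, applying $\gamma$, and evaluating the second copy in $\chi_P$.

(a) For even $A\in\fA_Q$, we have
\[
\norm{[c^\#(e),\Lambda(A)]}\leq\norm{[\gamma^{-1}(c_1^\#(e)),A]}\leq2\norm A\,\norm{1_Q\cos(\pi K/2)e}.
\]
By \eqref{eq:average}, it suffices to show that the last norm is $O(|z|^{-\infty})$ when $z=z_e\notin V_R$ and $R\geq2\ell$. There are three cases.

If $|x|\leq3y/4$, then $\dist(z,\Gamma^c)\geq|z|/8$, and we use $\norm{\cos(\pi K/2)e}\leq2\norm{(1-K)e}$. If $y<0$, then $z\notin Q$ and $\dist(z,\Gamma)\geq|z|/2$, and we use $\norm{(1-\cos(\pi K/2))e}\leq2\norm{Ke}$. Otherwise $\dist(z,Q)\geq3|z|/4$. Here we use that $\cos(\pi K/2)$ has a rapidly decaying kernel, which holds because the polynomially weighted Schur norms are submultiplicative.

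(b) Replace $\Gamma$ by finite subsets increasing to it. The corresponding operators $K$ converge strongly, so the corresponding maps $\Lambda$ converge pointwise in norm. We may thus assume that $K$ has finite rank. Choose orthonormal eigenvectors $g_i$ with eigenvalues $k_i>0$ that span its range, each lying in the range or the kernel of $P$. Then $\gamma$ is implemented by $e^{\pm\pi X/2}$, where
\[
X=\sum_ik_i\big(c_2^*(g_i)c_1(g_i)-c_1^*(g_i)c_2(g_i)\big).
\]
Let $\iota\zeta=\zeta\otimes\Omega_{\chi_P}$. Write $d_i=c^*(g_i)$ if $Pg_i=g_i$, and $d_i=c(g_i)$ otherwise. The terms of $X\iota\zeta$ contain mutually orthogonal excitations of the second copy. Therefore
\[
\norm{X\iota\zeta}^2=\sum_ik_i^2\norm{d_i\zeta}^2\leq\sum_ik_i\norm{d_i\zeta}^2\leq\ex(\zeta)^2.
\]
So the implementing unitary $V$ moves $\iota\zeta$ by at most $2\ex(\zeta)$. Since $\Lambda(A)=\iota^*V^*AV\iota$,
\[
\norm{\Lambda(\bA)\Omega-\Psi}\leq\norm{\bA V\iota\Omega-V\iota\Psi}\leq2\ex(\Omega)+\norm{\bA\Omega-\Psi}+2\ex(\Psi).\qedhere
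\]
\end{proof}

\subsection{Proof of the Main Theorem}

\begin{theorem}\label{thm:main}
Let $\psi$ be an even pure state of a spin or fermion system on $\bbZ^2$ with bounded on-site dimension. If $\psi$ has zero correlation length, then no tensor power of $\psi$ is in the same phase as a Chern insulator or topological superconductor with nonzero Chern number.
\end{theorem}

\begin{proof}
Suppose otherwise. By Lemma~\ref{lem:reduction} we may assume \eqref{eq:reduction}. Let $\tau$ be the state of Theorem~\ref{thm:capacity}, and apply Section~\ref{sec:transport} to it. Fix $\delta=1/100$. We choose $\ell$ and $R$ first, and $N$ last.

By Lemma~\ref{lem:vacuum} and Theorem~\ref{thm:transport}(c), both $\ex(\Omega)^2$ and $\ex(\Psi)^2$ are at most a constant times $\sum_{y\geq\ell}y^{-3}$, for every $N$. Fix $\ell$ so that $\ex(\Omega)$ and $\ex(\Psi)$ are at most $\delta$. Then fix $R$ so large that the following hold for all even contractions $A$:
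\begin{enumerate}
\item[(i)] if $A\in\fA_Q$, then $\norm{\Lambda(A)-\bbE_{V_R}\Lambda(A)}\leq\delta$;
\item[(ii)] if $A\in\fA_{V_R}$, then $\norm{\beta(A)-\bbE_{W\cup B_{2R}}\beta(A)}\leq\delta$;
\item[(iii)] if $A\in\fA_{W_{2R}}$, then $\norm{\beta^{-1}(A)-\bbE_Q\beta^{-1}(A)}\leq\delta$.
\end{enumerate}
Condition (i) is Lemma~\ref{lem:cleaning}(a). For (ii) and (iii) we use \eqref{eq:LR1} within $\bbH$. When $R$ is large, every pair $z,z'$ in the sum satisfies $\max(|z|,|z'|)>2R$, and $|z-z'|$ is at least a fixed positive multiple of this maximum. The sums therefore tend to zero.

Now let $N=2^{2l-1}$ be arbitrary, and take $(A_j)$ and $\Psi$ from Theorem~\ref{thm:transport}. Apply the Kaplansky density theorem to matrices over $\fA_Q$ and take even parts. This gives a row contraction $(\tilde A_j)$ of even elements of $\fA_Q$ such that $N^{-1/2}(\tilde A_j\Omega)_j$ is within $\delta$ of $\Psi$. By Lemma~\ref{lem:cleaning}(b), $N^{-1/2}(\Lambda(\tilde A_j)\Omega)_j$ is within $5\delta$ of $\Psi$.

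By (i) and (ii), there is a finite set $T\subset W\cup B_{2R}$ such that
\[
\hat A_j=\bbE_T\beta\Lambda(\tilde A_j)
\]
is within $4\delta$ of $\beta\Lambda(\tilde A_j)$ for every $j$. The $\hat A_j$ form a row contraction, and
\[
\hat\Psi=N^{-1/2}\big(\beta^{-1}(\hat A_j)\Omega\big)_j\qquad\text{satisfies}\qquad\norm{\hat\Psi-\Psi}\leq9\delta.
\]

Let $\Pi\in\fA_{W_{2R}}$ be the projection that Theorem~\ref{thm:capacity} assigns to $(\hat A_j)$. Since $\tau(\Pi)=1$, the operator $1-\beta^{-1}(\Pi)$ annihilates $\Omega$. By (iii) it is within $\delta$ of $\fM$, so \eqref{eq:onesided} gives $\norm{\Psi-\beta^{-1}(\Pi)\Psi}\leq3\delta$. We conclude that
\[
\frac{C_{2R}}N\geq\frac1N\sum_j\tau(\hat A_j^*\Pi\hat A_j)=\norm{\beta^{-1}(\Pi)\hat\Psi}^2\geq\Big(\frac12-12\delta\Big)^2>\frac19.
\]
Since $R$ was chosen independently of $N$, this is a contradiction for large $N$.
\end{proof}

\subsection{Consequences for Circuits and Parametrized Systems}

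A \emph{quantum cellular automaton} is an automorphism that enlarges supports by a bounded distance; finite-depth circuits are examples. A pure state $\psi$ is \emph{invertible by a circuit} if, for some state $\psi'$, the stack $\psi\otimes\psi'$ is obtained from a pure product state by a finite-depth circuit.

Next, consider a finite-depth circuit on $\bbZ^3$ that preserves a pure product state $\phi$. Turning on its layers one after another gives a system parametrized by the circle and based at $\phi$. If we keep only the gates in a half-space, the resulting state agrees with $\phi$ on every site outside a slab of bounded thickness. It is therefore the product of $\phi$ outside the slab with a pure state on the slab. We regard the latter as a state on $\bbZ^2$ and call it the state \emph{pumped} by the loop.

\begin{corollary}\label{cor:circuits}
Assume that the on-site dimensions are bounded. Let $\psi$ be a pure state on $\bbZ^2$ that is invertible by a circuit, or is obtained from a pure product state by a quantum cellular automaton, or is pumped by a loop as above. Then no tensor power of $\psi$ is in the same phase as a Chern insulator or topological superconductor with nonzero Chern number.
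\end{corollary}

\begin{proof}
The image of a product state under a quantum cellular automaton has zero correlation length. So does its restriction to one layer of a stack, or to a slab. Theorem~\ref{thm:main} thus applies in each case.
\end{proof}

Neither of the two essential hypotheses of Theorem~\ref{thm:main} can be dropped. Ordinary Chern insulators show that exponentially decaying correlations are compatible with chirality, and the states of \cite{JST} show that zero correlation length is compatible with it on infinite-dimensional sites. A lattice model of Kitaev's spectrum that contains the Chern phases must therefore allow either tails or sites of unbounded dimension.

\end{document}
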